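\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hZ}{\widehat{\mathbb Z}}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\ee}{\mathbf e}
\newcommand{\hpi}{\widehat\pi_1}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\Vect}{\operatorname{Vect}}

\begin{document}
\title{Completeness of quantum 3--manifold invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every modular category defines an invariant of closed oriented 3--manifolds. We determine how much of a manifold these invariants see when taken together. Two manifolds have the same quantum invariants, up to the framing anomaly, if and only if they have the same oriented prime summands, except that an Anosov torus bundle may be exchanged for another one whose monodromy is conjugate to it modulo every integer. In particular, quantum invariants classify rational homology spheres. Unitary Turaev--Viro invariants already suffice. The main tool is the refinement of the $\mathfrak{sl}_N$ invariants by invertible objects. We use it to read off Reidemeister torsion from finite covers and to remove the ambiguity left by the profinite fundamental group.
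\end{abstract}
\maketitle

\section{Introduction}

The work of Witten, Reshetikhin and Turaev \cite{Wi,RT,Tu} attaches a number $\tau_\C(M)$ to a closed oriented 3--manifold $M$ and a modular category $\C$. The Turaev--Viro invariant $\TV_\A(M)$ of a spherical fusion category $\A$ is, up to normalization, the case where $\C$ is the center of $\A$ \cite{TV2}. A basic question is how well all these numbers together separate manifolds. Versions of it appear in the problem list \cite[Sections 7 and 9]{Oh}.

The $\mathfrak{sl}_2$ invariants do not suffice \cite{Li}. Neither do the invariants of finite groups, which depend only on the profinite completion of $\pi_1M$ and on the fundamental class. Funar \cite{Fu} found a limitation shared by all modular categories. To describe it we need some terminology.

\begin{dfn}
For $A\in\SL_2(\Z)$ let $T_A$ be the oriented torus bundle with monodromy $A$. It is an \emph{Anosov bundle} if $|\tr A|>2$. Two matrices are \emph{locally conjugate} if their images in $\SL_2(\Z/n)$ are conjugate for every $n$.
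\end{dfn}

Funar showed that locally conjugate matrices give bundles with the same Turaev--Viro invariants, and that infinitely many such pairs of bundles are not homeomorphic. Our main result says that there is no other failure. We write $\cong$ for orientation preserving homeomorphism, and $\Delta_\pm$ for the value of the $\pm1$--framed unknot with the Kirby color. Thus $\Delta_+/\Delta_-$ is the framing anomaly of $\C$.

\begin{theorem}\label{main}
For closed connected oriented 3--manifolds $M$ and $M'$ the following are equivalent.
\begin{enumerate}[\rm(a)]
\item $\TV_\A(M)=\TV_\A(M')$ for every unitary fusion category $\A$.
\item There is an integer $n$ such that $\tau_\C(M)=(\Delta_+/\Delta_-)^n\,\tau_\C(M')$ for every modular category $\C$.
\item There are a manifold $P$, an integer $s\ge0$ and Anosov bundles $T_{A_i},T_{B_i}$, with $A_i$ locally conjugate to $B_i$, such that
$$M\cong P\,\#\,T_{A_1}\#\cdots\#\,T_{A_s},\qquad M'\cong P\,\#\,T_{B_1}\#\cdots\#\,T_{B_s}.$$
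\end{enumerate}
\end{theorem}

Hence a manifold without Anosov summands, for instance a rational homology sphere, is determined by its quantum invariants together with its orientation. In general only finitely many manifolds share a given set of invariants, since $\SL_2(\Z)$ has finitely many hyperbolic conjugacy classes of each trace. The same completeness holds for manifolds with boundary.

\begin{theorem}\label{relative}
Let $W,W'$ be compact connected oriented 3--manifolds with the same non-empty boundary $\Sigma$, and assume that $W$ has no Anosov bundle as a connected summand. If $W$ and $W'$ define the same vector in $\TV_\A(\Sigma)$ for every unitary fusion category $\A$, then $W\cong W'$ relative to $\Sigma$.
\end{theorem}

It is known that quantum invariants determine the profinite completion $\hpi M$ (see \cite{Fu}). This group determines the prime and JSJ decompositions \cite{WZ2}, and by a recent theorem of Xu \cite{Xu} (see also \cite{Ho}) it determines the hyperbolic pieces. For hyperbolic manifolds Theorem \ref{main} follows quickly from Xu's theorem, and we claim nothing new there. That theorem is not used when there is no hyperbolic piece.

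The difficulty lies where the profinite completion fails. This happens for lens spaces, for the Seifert manifolds found by Hempel \cite{He}, and for the graph manifolds found by Wilkes \cite{W2}. Liu \cite{Liu} separated some of Hempel's pairs by $\mathfrak{sl}_2$ invariants, and Hansen and Takata \cite{HT} separated further pairs of lens spaces by passing to higher rank. One also has to recover orientations, and to isolate the factors of a connected sum although some of their invariants may vanish.

We treat all these cases with the refinements by invertible objects studied by Beliakova, Blanchet and Contreras \cite{BBC}. Let $Z_k(M,v)$, for $v\in H_1(M;\Z/N)$, be the homological refinement of the $\mathfrak{sl}_N$ invariant at level $k$. Put $\ee(x)=\exp(2\pi ix)$. For a lens space $L$ whose Heegaard solid tori have cores $c_1,c_2$, and for $0\ne x\in H_1(L)$, set
$$t_L(x)=|1-\ee(\lk(x,c_1))|^{-1}\,|1-\ee(\lk(x,c_2))|^{-1}.$$
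This is the absolute value of the Reidemeister torsion at the character $\ee(\lk(x,\cdot))$.

\begin{theorem}\label{torsion}
Let $L$ be a lens space with $|H_1(L)|=p$, and let $N$ be a multiple of $2p$. As $k\to\infty$ through multiples of $2N$, we have $Z_k(L,0)\neq0$ eventually, and for $x\ne0$
$$\lim_{k\to\infty}\ k\,\left|\frac{Z_k(L,x)}{Z_k(L,0)}\right|=\frac{2\pi N}{p}\;t_L(x).$$
\end{theorem}

In a graph manifold whose pieces have large genus, the invariants are dominated by invertible objects and reduce to those of lens spaces. We construct finite covers of this kind. Theorem \ref{torsion} then forces a profinite isomorphism that respects quantum invariants to send Seifert fibers to Seifert fibers or their inverses, rather than to other profinite powers of them.

\vspace*{2mm}
\textbf{Organization of the paper.} Section 2 collects the facts we need on graded categories and refined invariants. Lens spaces are treated in Section 3 and graph manifolds of large genus in Section 4. In Section 5 we pass from quantum invariants to profinite isomorphisms of prime summands, and in Section 6 we study their effect on Seifert fibers. Theorems \ref{main} and \ref{relative} are proved in Section 7.

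\section{Graded categories and refined invariants}

Manifolds are connected and oriented, and they are closed unless we say otherwise. We normalize $\tau_\C$ as in \cite{BBC}, so that it is multiplicative under connected sum. With $D^2=\dim\C$, the TQFT normalization is $Z_\C(M)=D^{-1-b_1(M)}\tau_\C(M)$.

\subsection{Graded state sums}
Let $G$ be a finite group. By a \emph{$G$--category} we mean a unitary fusion category with a faithful grading $\A=\bigoplus_{g\in G}\A_g$. In the Turaev--Viro state sum, the degrees of the edge colors form a flat $G$--connection on the triangulation. Fix a flat connection with holonomy $\varphi:\pi_1M\to G$, sum only over the states with these degrees, and give each vertex the weight $(\dim\A_1)^{-1}$. The result is an invariant $\TV_\A(M,\varphi)$ of the conjugacy class of $\varphi$ \cite{TV1}.

We have $\dim\A=|G|\dim\A_1$, and a triangulation with $V$ vertices carries $|G|^{V-1}$ flat connections with a given holonomy. Therefore
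\begin{equation}\label{sum}
\TV_\A(M)=\frac1{|G|}\sum_{\varphi:\pi_1M\to G}\TV_\A(M,\varphi).
\end{equation}

\begin{lem}\label{constr}
Let $\A$ and $\A'$ be $G$--categories.
\begin{enumerate}[\rm(a)]
\item The invariant of $(M,\varphi)$ for the $G$--category $\bigoplus_g\A_g\boxtimes\A'_g$ is $\TV_\A(M,\varphi)\TV_{\A'}(M,\varphi)$.
\item For a homomorphism $f:H\to G$, the $H$--category $f^*\A=\bigoplus_h\A_{f(h)}\subset\A\boxtimes\Vect_H$ satisfies $\TV_{f^*\A}(M,\varphi)=\TV_\A(M,f\varphi)$.
\item For $\A=\Vect_G^\omega$ with $\omega\in H^3(G;U(1))$, we have $\TV_\A(M,\varphi)=\langle\omega,\varphi_*[M]\rangle$.
\item A homomorphism $\theta:\pi_1M\to G^n\rtimes S_n$ defines an $n$--sheeted covering of $M$ and a homomorphism $\psi_X:\pi_1X\to G$ for each of its components $X$. We have
$$\TV_{\A^{\boxtimes n}\rtimes S_n}(M,\theta)=\prod_X\TV_\A(X,\psi_X).$$
\end{enumerate}
\end{lem}

\begin{proof}
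Parts (a)--(c) are read off from the state sum. For (d), lift the triangulation to the covering. A state on $M$ with prescribed degrees is the same as a state with prescribed degrees on the covering. The multiplicity space of a triangle is the tensor product of those of its $n$ lifts. The weight of a vertex, edge or tetrahedron is the product of the weights of its lifts.
\end{proof}

Part (d) is the state sum form of a permutation orbifold; compare \cite{Ba}.

\subsection{Invertible objects}
Fix $N\ge2$, let $k$ be a positive multiple of $2N$, and put $r=k+N$. Let $\C_k$ be the unitary modular category of $\mathfrak{sl}_N$ at level $k$, and write $Z_k=Z_{\C_k}$. Its invertible objects are the powers of an object $J$ of order $N$. All other simple objects have dimension greater than $1$. The monodromy with $J$ makes $\C_k$ a $\Z/N$--category.

By our choice of $k$, the object $J$ has degree zero and twist $\ee(k(N-1)/2N)=1$. So $\C_k$ is $N$--refinable and non-spin in the sense of \cite{BBC}. By \cite[Section 6.2]{BBC}, the invariant $Z_k(M)$ is a sum of terms $Z_k(M,h)$ with $h\in H^1(M;\Z/N)$. Inserting a $J$--colored framed link of class $v\in H_1(M;\Z/N)$ multiplies each term by $\ee(h(v)/N)$. The resulting invariant thus depends only on $v$, and we denote it by $Z_k(M,v)$. Up to normalization it is the homological refinement of \cite[Section 7.1]{BBC}. It satisfies
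\begin{equation}\label{conn}
Z_k(M\#M',v+v')=D\,Z_k(M,v)Z_k(M',v'),\qquad Z_k(S^1\times S^2,0)=1.
\end{equation}

The next lemma is modeled on the refined state sums of Roberts \cite{Ro}.

\begin{lem}\label{fourier}
With a sign that depends only on conventions,
$$|Z_k(M,v)|^2=\frac1N\sum_{\psi\in H^1(M;\Z/N)}\ee(\pm\psi(v)/N)\,\TV_{\C_k}(M,\psi).$$
\end{lem}

\begin{proof}
Under the equivalence of $\C_k\boxtimes\C_k^{\rm rev}$ with the center of $\C_k$, the object $J\boxtimes J^{-1}$ becomes the unit object with half-braiding $\ee(\pm\deg/N)$. Color a link of class $v$ by this object. By unitarity, its surgery invariant is the left hand side. By \cite[Theorem 17.1]{TV2}, it is also given by the state sum in which each intersection of the link with a face of the dual skeleton contributes this half-braiding. By \eqref{sum}, that is the right hand side.
\end{proof}

\section{Refined invariants of lens spaces}

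Here we prove Theorem \ref{torsion}. Let $Q\subset P$ be the root and weight lattices of $\mathfrak{sl}_N$, so that $P$ consists of the $x\in\mathbb R^N$ with $\sum x_i=0$ and all $x_i-x_j\in\Z$. Simple objects of $\C_k$ are labeled by $\rho$--shifted weights, where $\rho_i=\frac{N+1}2-i$. Let $\varpi$ be the first fundamental weight.

Color the core $c_1$ by $\lambda$. The invariant of $L$ is then a matrix coefficient of the genus one representation. By the formula of Jeffrey and Hansen--Takata \cite{Je}, \cite[Theorem 2.6]{HT}, it equals
\begin{equation}\label{HT}
\sum_{\nu\in Q/pQ}\ \sum_{w\in S_N}\sgn(w)\,
\ee\Big(\frac{a|\lambda+r\nu|^2-2\langle\lambda+r\nu,w\rho\rangle}{2rp}\Big)
\end{equation}
up to a non-zero factor independent of $\lambda$. Here $a$ is prime to $p$, $\lk(c_1,c_1)=\pm a/p$ and $\lk(c_1,c_2)=\pm1/p$. The expression is alternating under the affine Weyl group. So for the color $J^j$ we may take $\lambda=\rho+rj\varpi$, at the cost of a sign.

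\subsection*{Proof of Theorem \ref{torsion}}
Since $p$ divides $r$ and $Q$ is even, the summand of \eqref{HT} depends on $\nu$ only through $\ee(\langle\nu,a\rho-w\rho\rangle/p)$. Only the $w$ with $a\rho-w\rho\in pP$ survive. Writing $(w\rho)_i=\rho_{\sigma(i)}$, this means that
$$\sigma(i)\equiv ai+t\pmod p\quad\text{for all } i,\text{ for some }t\in\Z/p.$$
For such $\sigma$, the factor $\ee(-j\langle\varpi,w\rho\rangle/p)=\ee(-j\rho_{\sigma(1)}/p)$ is $\ee(jt/p)$ times a phase that does not depend on $\sigma$.

Write $N=mp$, so that $m$ is even. Write $i=x+pu$ with $1\le x\le p$ and $0\le u<m$. Then
$$\rho_i=\beta(x)+p\gamma(u),\qquad \beta(x)=\tfrac{p+1}2-x,\qquad\gamma(u)=\tfrac{m-1}2-u.$$
We regard $\beta$ as a function on $\Z/p$. The surviving permutations are $\sigma(x,u)=(ax+t,\sigma_x(u))$ with arbitrary $\sigma_x\in S_m$. As $m$ is even, $\sgn\sigma=\prod_x\sgn\sigma_x$. As $\sum_u\gamma(u)=0$, we have
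$$\langle\rho,w\rho\rangle=mE(t)+p^2\sum_{x,u}\gamma(u)\gamma(\sigma_x(u)),\qquad E(t)=\sum_{x\in\Z/p}\beta(x)\beta(ax+t).$$
Summing over the $\sigma_x$ produces the $p$th power of $\det\big(\ee(-p\gamma(u)\gamma(u')/r)\big)_{u,u'}$. Up to a phase this is a Vandermonde determinant, and it is non-zero because $p(m-1)<r$. Hence there is $C>0$, independent of $j$, with
$$|Z_k(L,jc_1)|=C\,\Big|\sum_{t\in\Z/p}\ee(jt/p)\,\ee\big(-mE(t)/rp\big)\Big|.$$

For $j=0$ the sum tends to $p$. Suppose that $p\nmid j$, and put $\widehat\beta(j)=\sum_x\ee(jx/p)\beta(x)$. The sum is then
$$-\frac{2\pi i m}{rp}\sum_t\ee(jt/p)E(t)+O(r^{-2})=-\frac{2\pi i m}{rp}\,\widehat\beta(j)\widehat\beta(-aj)+O(r^{-2}).$$
Since $|\widehat\beta(j)|=p/|1-\ee(j/p)|$ and $r/k\to1$, the limit in the theorem is
$$\frac{2\pi m}{|1-\ee(j/p)|\,|1-\ee(aj/p)|}=\frac{2\pi N}p\,t_L(jc_1).\eqno\square$$

\section{Graph manifolds of large genus}

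\subsection{Plumbings}
By a \emph{plumbing} we mean a manifold $X$ cut along tori $T_e$ into solid tori and \emph{pieces} $F_v\times S^1$, where $F_v$ is a compact oriented surface. We require that each solid torus be adjacent to a piece. We also require that on each $T_e$ the fiber of an adjacent piece not be parallel to the fiber or meridian on the other side. We call the indices $v\in V$ vertices and the indices $e$ edges.

Fill both sides of $T_e\times I$ as follows. On the side of a solid torus, use that solid torus. On the side of a piece $v$, attach a solid torus whose meridian is the fiber, and call its core $c_{v,e}$, oriented as $\partial F_v$. The result $L_e$ is a lens space or $S^3$. Put $p_e=|H_1(L_e)|$. The \emph{type} of $X$ consists of its graph and the manifolds $L_e$ with their cores. It does not record the genera of the $F_v$.

Let $H=\bigoplus_eH_1(L_e)$. Let $\partial_v\in H$ be the sum of the $c_{v,e}$ over the boundary components of $F_v$, and let $K\subset H$ be the subgroup generated by the $\partial_v$. Fix $N$ divisible by every $2p_e$. A \emph{lift} of $x\in H$ is a class in $H_1(X;\Z/N)$ represented by curves on the tori $T_e$ whose classes in $L_e$ are the $x_e$. Define
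$$Y_k(x)=\Big|\sum_{j\in(\Z/N)^V}\ \prod_eZ_k\Big(L_e,\big(x+\textstyle\sum_vj_v\partial_v\big)_e\Big)\Big|.$$

\begin{lem}\label{pinch}
Let $X_m$ be plumbings of one type with $\chi(F_v)\to-\infty$ for every $v$. Let $\tilde x$ be any lift of $x$ to $X_m$. Then, for fixed $k$,
$$\lim_{m\to\infty}D^{\sum_v\chi(F_v)}\,|Z_k(X_m,\tilde x)|=Y_k(x).$$
\end{lem}

\begin{proof}
Let $e_\lambda$ be the vector of the solid torus whose meridian is the fiber and whose core is colored $\lambda$. Rescaled, these vectors are the idempotents of the Verlinde algebra, and the vector of $F\times S^1$ is
$$\sum_\lambda(\dim\lambda/D)^{\chi(F)}\,e_\lambda\otimes\dots\otimes e_\lambda.$$
By gluing, $D^{\sum\chi(F_v)}Z_k(X_m,\tilde x)$ equals, up to a phase,
$$\sum_{(\lambda_v)}\ \prod_v(\dim\lambda_v)^{\chi(F_v)}\prod_eZ_k(L_e;\lambda,x_e).$$
In the last factor, $c_{v,e}$ is colored $\lambda_v$ and the curves representing $x_e$ are colored $J$. This factor is a matrix coefficient of a unitary operator, so it has modulus at most $1$. Hence the terms in which some $\lambda_v$ is not invertible tend to $0$. For $\lambda_v=J^{j_v}$ the factor depends only on the total homology class in $L_e$, by Section 2.2. These terms give $Y_k(x)$.
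\end{proof}

Call an edge $e$ \emph{repeated} if there are two further edges $e',e''$ such that every $y\in K$ with $y_e\ne0$ also has $y_{e'}\ne0$ and $y_{e''}\ne0$.

\begin{lem}\label{repeat}
Let $e$ be repeated and $0\ne x\in H_1(L_e)\subset H$. Then $Y_k(0)\ne0$ for large $k$, and
$$\lim_{k\to\infty}k\,Y_k(x)/Y_k(0)=(2\pi N/p_e)\,t_{L_e}(x).$$
\end{lem}

\begin{proof}
Put $z_f(y)=Z_k(L_f,y_f)/Z_k(L_f,0)$ for an edge $f$ and $y\in H$. By Theorem \ref{torsion}, $z_f(y)=O(1/k)$ unless $y_f=0$, and in that case $z_f(y)=1$. Up to a positive factor independent of $x$, the number $Y_k(x)$ is the modulus of $\sum_{y\in x+K}\prod_fz_f(y)$.

For the coset $K$ itself this sum is $1+O(1/k)$. For the given $x$, every $y\ne x$ in $x+K$ has at least two non-zero components. Indeed, if $y_e\neq x$ these are $y_{e'}$ and $y_{e''}$, and if $y_e=x$ they are $y_e$ and one more. So the sum is $z_e(x)+O(1/k^2)$, and Theorem \ref{torsion} applies.
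\end{proof}

\subsection{Finite covers}
A \emph{graph manifold} is here an irreducible non-geometric manifold all of whose JSJ pieces are Seifert fibered.

\begin{lem}\label{covers}
In each of the following situations, $M$ has finite covers $X_m$ as in Lemma \ref{pinch}, with the additional property stated.
\begin{enumerate}[\rm(a)]
\item $M$ is a graph manifold. There are no solid tori, and every $L_e$ is $S^3$.
\item $M$ is a graph manifold and $n\ge3$ is given. There are no solid tori, every edge is repeated, and $L_e\cong\pm L(n,1)$.
\item $M$ is Seifert fibered over an orientable hyperbolic orbifold, has Euler number zero, and has a singular fiber of order $p$. There is one piece, the solid tori are neighborhoods of the singular fibers, and some repeated edge has $L_e\cong\pm L(p,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \cite[Lemma 2.1]{KL}, $M$ has a finite cover $X$ whose JSJ pieces are products $F_v\times S^1$ of genus at least two, and in which adjacent fibers have intersection number $\pm1$. Thus every $L_e$ is $S^3$.

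Let $m$ be odd. A product of $m$--cycles is an even permutation, hence a commutator in $S_m$. So $F_v$ has an $m$--fold cover in which each boundary circle has connected preimage. Take its product with the $m$--fold cover of $S^1$. On each boundary torus this is the cover given by $mH_1(T_e)$. These covers therefore glue to a cover $X_m$ of $X$ of the same type, in which $\chi(F_v)$ is multiplied by $m$.

(b) Start with the same $X$. Choose a non-separating curve $s_v\subset F_v$ for each $v$, and take the $n$--fold cyclic cover $X'$ dual to the union of the tori $s_v\times S^1$. It has the same vertices, and each edge is replaced by $n$ parallel copies.

There is a homomorphism $H_1(X')\to\Z/n$ sending every oriented fiber $h_v$ to $1$. Indeed, on each torus the two fibers form a basis, so the homomorphism is prescribed there. It extends over a piece if its values on the boundary circles of the base add up to zero. This holds because, for the product structure lifted from $X$, those values come in groups of $n$ equal ones.

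Let $X''$ be the corresponding cover. It has the same graph as $X'$. The first homology of the torus between $v$ and $w$ is now
$$\{xh_v+yh_w:\ x+y\equiv0\bmod n\},$$
and the fibers are $nh_v$ and $nh_w$. The class $h_v-h_w$ has intersection number $\pm1$ with both fibers. Hence it is parallel to both cores, and $L_e\cong\pm L(n,1)$. The $n$ parallel copies of an edge carry the same data, so every edge is repeated. Now apply the second paragraph of (a) to $X''$.

(c) The manifold $M$ is the mapping torus of a homeomorphism $f$ of finite order $d$ of a closed surface $F$, and its base orbifold is $O=F/\langle f\rangle$. The given singular fiber passes through a point around which $f^{d/p}$ rotates by an angle $2\pi b/p$. Its lens space is $\pm L(p,b)$. Replacing $f$ by a power prime to $d$ amounts to passing to a finite cover, so we may assume $b=1$.

Let $O$ have genus $g$ and $s$ cone points. Its cohomology with coefficients in a faithful character of $\Z/d$ is concentrated in degree one and has dimension $2g-2+s>0$. So $f$ has a primitive $d$th root of unity as an eigenvalue on $H_1(F)$. For each prime $\ell\equiv1\pmod d$ we obtain a quotient $\Z/\ell$ of $H_1(F)$ on which $f$ acts with order $d$. This gives a surjection
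$$\pi_1O\to\Z/\ell\rtimes\Z/d.$$
The group of each cone point injects into $\Z/d$. In the affine action on $\Z/\ell$ it therefore fixes one point and acts freely on the others. In the corresponding $\ell$--fold cover of $O$, exactly one cone point lies over each cone point, and it has the same order. In particular the genus tends to infinity with $\ell$.

Take the threefold cyclic cover of this orbifold dual to a non-separating curve, and pull back the Seifert fibration. Each singular fiber of $M$ now occurs three times. Since $c_{v,e}$ generates $H_1(L_e)$, every edge is repeated.
\end{proof}

\begin{lem}\label{nonzero}
For given $N$ and $k$, every irreducible manifold has a finite cover $X$ with $Z_k(X)\ne0$.
\end{lem}

\begin{proof}
If the fundamental group is finite, take $X=S^3$. If some finite cover fibers with monodromy $f$, then $|Z_k|$ of its $j$--fold cyclic cover is $|\tr U^j|$, where $U$ is the action of $f$ on the state space of the fiber. This space is non-zero and $U$ is invertible, so the trace is non-zero for some $j\ge1$.

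By geometrization and \cite{Ag,PW}, only graph manifolds and $\widetilde{\SL}_2$--manifolds remain. The former have the covers of Lemma \ref{covers}(a). The latter are covered by circle bundles over surfaces of arbitrarily large genus, which are plumbings with one piece and one solid torus. In both cases every $L_e$ is $S^3$, so $Y_k(0)>0$, and Lemma \ref{pinch} applies.
\end{proof}

\section{From quantum invariants to profinite isomorphisms}

\subsection{Profinite completions}
Fundamental groups of compact 3--manifolds and of 2--orbifolds are residually finite and good in the sense of Serre, and the profinite topology of a 3--manifold group induces the full profinite topology on its JSJ subgroups; see \cite{AFW}. We use the following results about an isomorphism $\Phi:\hpi M\to\hpi M'$.

\begin{enumerate}[(P1)]
\item The prime decompositions of $M$ and $M'$ contain the same number of copies of $S^1\times S^2$. Their irreducible summands $M_i,M_i'$ can be numbered so that $\Phi(\hpi M_i)$ is conjugate to $\hpi M'_i$ \cite[Theorem A]{WZ2}.
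\item If $M$ is aspherical and geometric, then $M'$ has the same geometry \cite{WZ1}. If this geometry is Nil, then $M'\cong\pm M$ \cite{W1}.
\item If $M$ is irreducible and non-geometric, then $\Phi$ is induced by an isomorphism of the profinite JSJ trees. It therefore gives an isomorphism of JSJ graphs and isomorphisms $\Phi_v,\Phi_e$ of the completed vertex and edge groups, compatible up to conjugation in the vertex groups. Seifert pieces correspond to Seifert pieces \cite[Theorem B]{WZ2}, \cite{W2}.
\item Consider Seifert manifolds, possibly with boundary, whose base is a hyperbolic orbifold or a disk with two cone points of order two. An isomorphism of their completed groups preserves the closure of the fiber subgroup \cite{W1,W2}. The conjugacy classes of maximal finite subgroups of the completed orbifold group correspond to the cone points \cite{BCR}.
\item Every isomorphism between the completed groups of two finite volume hyperbolic 3--manifolds is induced, up to conjugation, by a homeomorphism \cite{Xu}. The completed cusp subgroups form a malnormal family \cite{WZ1}.
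\end{enumerate}

A twisted $I$--bundle over the Klein bottle is always given its fibration over the disk, so (P4) applies to all Seifert JSJ pieces.

The isomorphism $\Phi$ matches each finite cover $X$ of $M$ with a finite cover $X'$ of $M'$. It restricts to an isomorphism of their completed groups, and we write $\Phi_*$ for the induced map on $H_1(\,\cdot\,;\Z/N)$. We say that $\Phi$ has \emph{degree one} if $(\psi\Phi)_*[M]=\psi_*[M']$ in $H_3(G;\Z)$ for every homomorphism $\psi$ from $\pi_1M'$ to a finite group $G$. By transfer, this property passes to corresponding finite covers. For aspherical manifolds it says that $\Phi$ preserves the generator $[M]$ of $H_3(\hpi M;\hZ)\cong\hZ$.

We shall often use that a rational number which is a unit of $\hZ$ is $\pm1$, and that $-1$ is not a square in $\hZ$.

\subsection{An isomorphism respecting all graded invariants}

\begin{pro}\label{Phi}
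Assume condition {\rm(a)} of Theorem \ref{main}. Then there is an isomorphism $\Phi:\hpi M\to\hpi M'$ of degree one such that
$$|Z_k(X,v)|=|Z_k(X',\Phi_*v)|$$
for all corresponding finite covers $X,X'$ and all $N,k,v$.
\end{pro}

\begin{proof}
Let $\A$ be a $G$--category. Apply \eqref{sum} to the subcategories $\bigoplus_{h\in H}\A_h$ for all subgroups $H\subset G$. Induction on $|H|$ gives
$$\sum_{\varphi:\pi_1M\twoheadrightarrow G}\TV_\A(M,\varphi)=\sum_{\psi:\pi_1M'\twoheadrightarrow G}\TV_\A(M',\psi).$$
Equivalence classes of $G$--categories form a monoid under the product of Lemma \ref{constr}(a), with unit $\Vect_G$. Each summand above, as a function of $\A$, is a homomorphism from this monoid to $(\mathbb C,\cdot)$. By Dedekind's lemma, distinct homomorphisms are linearly independent. Hence every surjection $\varphi$ has a \emph{partner}, that is, a surjection $\psi$ with $\TV_\A(M,\varphi)=\TV_\A(M',\psi)$ for all $\A$.

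Write $\hpi M$ as the inverse limit of a sequence of finite quotients $\varphi_n:\pi_1M\to G_n$. The partners of $\varphi_n$ form a finite non-empty set. By Lemma \ref{constr}(b), these sets form an inverse system. A point of its limit is a continuous surjection $\hpi M'\to\hpi M$. By symmetry there is also a surjection in the other direction. Finitely generated profinite groups are Hopfian, so our surjection is an isomorphism. Let $\Phi$ be its inverse.

Every homomorphism from $\pi_1M$ to a finite group factors through some $G_n$. So Lemma \ref{constr}(b) gives
$$\TV_\A(M,\psi\Phi)=\TV_\A(M',\psi)$$
for all $G$, all $G$--categories $\A$ and all $\psi:\pi_1M'\to G$. By Lemma \ref{constr}(c), $\Phi$ has degree one.

Finally, let $X'$ be an $n$--fold cover of $M'$. A homomorphism $\psi:\pi_1X'\to\Z/N$ induces a homomorphism $\theta:\pi_1M'\to(\Z/N)^n\rtimes S_n$, and $\theta\Phi$ is induced from $\psi\Phi$. By Lemma \ref{constr}(d), $\TV_{\C_k}(X,\psi\Phi)=\TV_{\C_k}(X',\psi)$. Lemma \ref{fourier} completes the proof.
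\end{proof}

\subsection{Prime summands}

\begin{dfn}
Two irreducible manifolds $M,M'$ are \emph{matched} by an isomorphism $\Phi:\hpi M\to\hpi M'$ if $\Phi$ has degree one and the following holds. For all corresponding finite covers $X,X'$ and all $N,k$, there is $c>0$ such that $|Z_k(X,v)|=c\,|Z_k(X',\Phi_*v)|$ for every $v$.
\end{dfn}

\begin{pro}\label{summands}
Let $\Phi$ be as in Proposition \ref{Phi}. Then the isomorphism $\Phi_i:\hpi M_i\to\hpi M_i'$ given by {\rm(P1)} matches $M_i$ with $M_i'$.
\end{pro}

\begin{proof}
Extend a homomorphism $\psi:\pi_1M_i'\to G$ to $\pi_1M'$ by killing the other free factors. Then $\psi\Phi$ kills $\pi_1M_j$ for $j\ne i$, and the summands $S^1\times S^2$ contribute nothing to $H_3(G;\Z)$. Hence $(\psi\Phi_i)_*[M_i]=\psi_*[M_i']$, and $\Phi_i$ has degree one.

Fix $N$, $k$ and a finite cover $X_i$ of $M_i$. Put $a(v)=|Z_k(X_i,v)|$ and $b(v)=|Z_k(X_i',\Phi_{i*}v)|$. If both functions vanish identically, there is nothing to prove. By symmetry we may assume that $a(v_0)\ne0$ for some $v_0$. For $j\neq i$, use Lemma \ref{nonzero} to choose a finite cover $X_j$ of $M_j$ with $Z_k(X_j)\ne0$.

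Take a finite set whose size is divisible by the degrees of all the $X_j$, including $X_i$. Let each $\pi_1M_j$ act on it as a disjoint union of copies of $\pi_1M_j/\pi_1X_j$, and let the infinite cyclic free factors act trivially. An orbit of the resulting action of $\pi_1M$ defines a connected cover $X$ of $M$. It is a connected sum of copies of the $X_j$ and of $S^1\times S^2$, and $X_i$ occurs $s\ge1$ times.

The map $\Phi$ identifies the orbits of $\hpi M_j$ with those of a conjugate of $\hpi M'_j$. So $X'$ is the corresponding sum of copies of the $X_j'$ and of $S^1\times S^2$, and $\Phi_*$ acts on the homology of each copy of $X_j$ by $\Phi_{j*}$.

Place the class $v$ on one copy of $X_i$, the class $v_0$ on the other copies, and $0$ elsewhere. Proposition \ref{Phi} and \eqref{conn} give
$$\alpha\,a(v)\,a(v_0)^{s-1}=\beta\,b(v)\,b(v_0)^{s-1},$$
where $\alpha>0$ and $\beta\ge0$ do not depend on $v$. Taking $v=v_0$ shows that $\beta\,b(v_0)^s>0$. Hence $a=cb$ with $c>0$.
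\end{proof}

\section{Scale factors}

In the setting of (P4), an isomorphism sends the fiber $h$ to $h'^\lambda$ for some $\lambda\in\hZ^\times$. We call $\lambda$ the \emph{scale factor}. It is defined up to sign, and it is unchanged on passing to corresponding finite covers.

The base is orientable exactly when $h$ is central. In general the centralizer of $h$ defines the orientation cover of the base, so these covers correspond to each other under the isomorphism. The next two lemmas follow the analysis of Wilkes \cite{W1,W2}, but they keep track of the given isomorphism and of orientations.

\subsection{Seifert invariants}
For a Seifert manifold with singular fibers $c_i$ of orders $p_i$, we write $q_i\in\Z/p_i$ for the oriented Seifert invariants and $\eu$ for the Euler number.

\begin{lem}\label{seifert}
Let $M$ be Seifert fibered over an orientable hyperbolic orbifold, and let $\Phi:\hpi M\to\hpi M'$ have degree one and scale factor $\lambda$. Then $M'$ fibers over the same orbifold. The singular fibers can be numbered so that $\Phi(c_i)$ is conjugate to $c_i'^\lambda$, and
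$$q_i'\equiv\lambda^2q_i\pmod{p_i},\qquad \eu'=\lambda^2\eu.$$
\end{lem}

\begin{proof}
Let $B,B'$ be the orbifold groups, and let $x_i,x_i'$ be the standard generators of their cone groups. By (P4), $\Phi$ induces an isomorphism $\widehat B\to\widehat B'$ that sends $x_i$ to a conjugate of $x_i'^{\mu_i}$, and $p_i'=p_i$. The genera agree because the first Betti numbers do. The preimage of $\langle x_i\rangle$ in $\hpi M$ is a copy of $\hZ$ generated by $c_i$, where $c_i^{p_i}=h$. So $\Phi(c_i)$ is conjugate to $c_i'^\lambda$.

Let $\mu\in\hZ^\times$ be the degree of $\Phi$ on $H_2$ of a surface subgroup of finite index in $B$. On the corresponding circle bundle $\Phi$ has degree $\lambda\mu$, so $\lambda\mu=1$.

A class $y\in H^2(B';\Z)$ has a degree $\deg y\in\Q$ and restrictions $y_i\in H^2(\langle x_i'\rangle;\Z)=\Z/p_i$. All families $(y_i)$ occur, and $\deg y\equiv\sum y_i/p_i$ modulo $\Z$. By goodness, $\Phi^*$ is defined after tensoring with $\hZ$. It multiplies $\deg y$ by $\mu$ and $y_i$ by $\mu_i$. Applying the same congruence to $\Phi^*y$ gives $\mu_i\equiv\mu\pmod{p_i}$.

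The extension classes $y,y'$ of $M,M'$ satisfy $\Phi^*y'=\lambda y$. Therefore $\mu q_i'\equiv\lambda q_i$ and $\mu\eu'=\lambda\eu$.
\end{proof}

\begin{lem}\label{jsj}
Let $M$ be irreducible and non-geometric, and let $\Phi:\hpi M\to\hpi M'$ have degree one.
\begin{enumerate}[\rm(a)]
\item Each $\Phi_e$ has determinant $1$, when the tori are oriented as boundaries of corresponding pieces.
\item For adjacent Seifert pieces $v,w$ we have $\lambda_v\lambda_w=\pm1$. Their fibers have the same intersection number in $M$ and in $M'$, up to sign.
\item If $M$ has a hyperbolic piece, or if some scale factor is $\pm1$, then $M\cong M'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The isomorphism of trees in (P3) gives an isomorphism of Mayer--Vietoris sequences with coefficients in $\hZ$. By goodness, these are the usual sequences tensored with $\hZ$. The connecting map sends $[M]$ to $\sum_e[T_e]$, and the claim follows.

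(b) By (a), $h_v\cdot h_w=\lambda_v\lambda_w\,(h'_v\cdot h'_w)$. Both intersection numbers are non-zero integers.

(c) By (P5), on a hyperbolic piece $\Phi_v$ is induced by a homeomorphism. By malnormality this homeomorphism induces $\Phi_e$ on each boundary torus, and by (a) it preserves orientation. In particular these $\Phi_e$ are integer matrices, so adjacent Seifert pieces have scale factor $\pm1$.

Under either hypothesis, (b) now shows that all scale factors are $\pm1$. On a torus between two Seifert pieces, $\Phi_e$ then sends two independent integer vectors to integer vectors. So it is rational, and hence integral. It remains to find, for each Seifert piece $S$, a homeomorphism $S\to S'$ that induces the $\Phi_e$ on the boundary. All these homeomorphisms then glue.

Suppose first that the base of $S$ is orientable. Orient the fibers so that $\Phi_v(h)=h'$. On each boundary torus choose a section $s_j$, and let $s_j'$ be its image under $\Phi_e$. It is a section for $S'$, by (a). The pair $(S,(s_j))$ is classified by three data: the genus of the base, the pairs $(p_i,q_i)$, and the rational number $\kappa$ defined by $\sum_js_j=\kappa h$ in $H_1(S;\Q)$. The genus and $\kappa$ are preserved, because $\Phi_v$ is an isomorphism on $H_1\otimes\hZ$.

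As in Lemma \ref{seifert}, $x_i$ is sent to a conjugate of $x_i'^{\mu_i}$. In the first homology of the base orbifold, the $x_i$ generate $\bigoplus\Z/p_i$, and $\sum x_i=-\sum s_j$. Hence $\mu_i\equiv1\pmod{p_i}$. Lift $x_i$ to $\pi_1S$ so that $x_i^{p_i}h^{q_i}=1$, and do the same for $S'$. Then $\Phi_v(x_i)$ is conjugate to $x_i'h'^{n_i}$ with $n_i\in\hZ$. Taking $p_i$th powers gives $q_i'\equiv q_i\pmod{p_i}$. So there is an orientation preserving homeomorphism taking $h$ to $h'$ and $s_j$ to $s_j'$.

If the base is not orientable, apply this computation to its orientation cover. In that cover each cone point and each boundary torus occurs twice, and the relative Euler number $\kappa$ is doubled. So the classifying data of $S$ and $S'$ again agree, and we get a homeomorphism inducing $\pm\Phi_e$ on each boundary torus. Sliding a boundary circle of the base around an orientation reversing loop changes the sign on that torus only. Thus all the signs can be corrected.
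\end{proof}

\subsection{Quantum invariants fix the scale factor}

\begin{pro}\label{scale}
Let $M$ and $M'$ be matched by $\Phi$.
\begin{enumerate}[\rm(a)]
\item If $M$ is as in Lemma \ref{covers}{\rm(c)}, then $\lambda\equiv\pm1\pmod p$.
\item If $M$ is a graph manifold, then some scale factor is $\pm1$.
\end{enumerate}
\end{pro}

\begin{proof}
In case (a), take the covers $X_m$ of Lemma \ref{covers}(c) and the edge $e$ given there. Let $c$ be the singular fiber, which is a core of $L_e$. By Lemma \ref{seifert}, the corresponding covers $X_m'$ are plumbings with the same graph, the same $\chi(F_v)$ and the same orders. The edge $e$ is repeated in $X_m'$, since three singular fibers have order $p$. The map $\Phi_*$ sends the class of $c$ to $u$ times the class of $c'$, where $u=\pm\lambda$.

In case (b), let $\lambda$ be the scale factor of a piece of $M$ with hyperbolic base. Such a piece exists because $M$ is not geometric. Fix an integer $p\geq3$ and take the covers of Lemma \ref{covers}(b) with $n=p$. By (P3), (P4) and Lemma \ref{jsj}(b), the $X_m'$ are again plumbings with the same graph, the same $\chi(F_v)$ and the same orders.

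Each $\Phi_e$ preserves the span of the two fibers, so it induces an isomorphism $H_1(L_e)\to H_1(L_e')$. This sends $c_{v,e}$ to $\lambda_v^{-1}c'_{v,e}$, because $\det\Phi_e=1$. Hence $\partial_v$ goes to $\lambda_v^{-1}\partial_v'$, and the edges of $X'_m$ are repeated. Choose $v$ over the given piece, an edge $e$ at $v$, and put $c=c_{v,e}$. Then $\Phi_*$ sends a lift of $c$ to a lift of $uc'$, where $u=\pm\lambda^{-1}$.

In both cases there are only finitely many possible types for $X_m'$. Passing to a subsequence, we may assume that the type and $u$ do not depend on $m$. Let $N$ be divisible by twice the order of every edge, and let $\tilde c$ be the lift of $c$ just considered. Since $M$ and $M'$ are matched,
$$|Z_k(X_m,\tilde c)|\,|Z_k(X_m',0)|=|Z_k(X_m,0)|\,|Z_k(X'_m,\Phi_*\tilde c)|.$$
Letting $m\to\infty$, Lemma \ref{pinch} gives $Y_k(c)Y_k'(0)=Y_k(0)Y_k'(uc')$. Letting $k\to\infty$, Lemma \ref{repeat} gives $t_{L_e}(c)=t_{L'_e}(uc')$.

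Now $L_e\cong\pm L(p,1)$, so this reads
$$|1-\ee(1/p)|^2=|1-\ee(u/p)|\,|1-\ee(a'u/p)|$$
for some $a'$ prime to $p$. Each factor on the right is at least $|1-\ee(1/p)|$, so $u\equiv\pm1\pmod p$. This proves (a). In case (b) it holds for every $p\ge3$, and therefore $\lambda=\pm1$.
\end{proof}

\section{The classification}

\subsection{Strategy of the proof}
By (P1) and Propositions \ref{Phi} and \ref{summands}, the implication (a)$\Rightarrow$(c) of Theorem \ref{main} reduces to the following statement. We prove it by going through the cases of geometrization.

\begin{pro}\label{irreducible}
If $M$ and $M'$ are matched by $\Phi$, then either $M\cong M'$, or both are Anosov bundles and their monodromies can be chosen locally conjugate.
\end{pro}

\subsection*{Proof of Proposition \ref{irreducible}, spherical case}
Let $M$ be a lens space with $|H_1(M)|=p$. Then so is $M'$. Theorem \ref{torsion} gives $t_M(x)=t_{M'}(\Phi x)$ for all $x\ne0$. Since $\Phi$ has degree one, it preserves the linking form. Hence, for every non-trivial character $\chi$ of $H_1(M)$,
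$$|1-\chi(c_1)|\,|1-\chi(c_2)|=|1-\chi(\Phi^{-1}c_1')|\,|1-\chi(\Phi^{-1}c_2')|.$$
Franz's independence lemma \cite[\S30]{Co} states that such an identity between generators of $\Z/p$ forces the multisets $\{\pm c_1,\pm c_2\}$ and $\{\pm\Phi^{-1}c_1',\pm\Phi^{-1}c_2'\}$ to be equal. So $\Phi$ takes a core of $M$ to a core of $M'$, with the same self-linking. This number determines an oriented lens space, so $M\cong M'$.

If $\pi_1M$ is finite and not cyclic, then $M'\cong\pm M$ \cite[Section 2.1]{AFW}, and $\pi_1M$ contains an element of order four. A Sylow 2--subgroup is cyclic or generalized quaternion. In the second case it acts on $S^3$ through left or through right multiplication by quaternions. In either case, the covers of $M$ with fundamental group $\Z/4$ are all $L(4,1)$ or all $-L(4,1)$. These two manifolds have non-isomorphic linking forms. As $\Phi$ has degree one on such a cover, $M'$ cannot be $-M$. \hfill$\square$

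\subsection*{Proof of Proposition \ref{irreducible}, solvable case}
Let $M=T_A$ and $M'=T_B$ be torus bundles with $b_1=1$. The completed fiber group is the preimage of the torsion in the abelianization, so $\Phi$ preserves it. Thus $\Phi$ acts on it by some $P\in\operatorname{GL}_2(\hZ)$, and on the quotient by some $\lambda\in\hZ^\times$, with
\begin{equation}\label{bundle}
PAP^{-1}=B^\lambda,\qquad\lambda\det P=1.
\end{equation}

\emph{Anosov bundles.} If $M$ is an Anosov bundle, so is $M'$, by (P2) and because $b_1=1$. The torsion of $H_1$ of the bundle and of its double cover determines $|2-\tr A|$ and $|2+\tr A|$. So $\tr A=\tr B$. Let $\varepsilon$ be an eigenvalue of $B$. Modulo every prime of $\Q(\varepsilon)$, \eqref{bundle} gives $\varepsilon^\lambda+\varepsilon^{-\lambda}\equiv\varepsilon+\varepsilon^{-1}$, and hence $\varepsilon^\lambda\equiv\varepsilon^{\pm1}$. Every sufficiently large integer is the order of $\varepsilon$ modulo some prime \cite{Sc}. It follows that $\lambda=\pm1$.

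If $\lambda=-1$, reverse the orientations of both the base and the fiber of $M'$. This replaces $B$ by another monodromy of the same oriented manifold and makes $\lambda=1$. Then $\det P=1$, and $A$ and $B$ are locally conjugate.

\emph{The other Sol manifolds.} Such a manifold is a union of two twisted $I$--bundles over the Klein bottle along a torus $T$. The quotient $\pi_1M/\pi_1T$ is the infinite dihedral group generated by two involutions $a,b$. Each of them acts on $H_1(T)$ as $\operatorname{diag}(1,-1)$ in a positively oriented basis, which is unique up to sign. The transition matrix $g$ between the two bases has no zero entry, since $ab$ is hyperbolic. The pair $\pm g$ determines $M$.

The Anosov bundle with monodromy $ab$ is the only double cover of $M$ with $b_1>0$, so $\Phi$ preserves it. By the previous case, $\Phi$ preserves the completion of $\pi_1T$ and sends $ab$ to $(a'b')^{\pm1}$ in the quotient. After conjugating $\Phi$, and exchanging the two halves of $M'$ if necessary, we may assume that $a\mapsto a'$ and $b\mapsto b'$.

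Then $\det P=1$ and $P$ is diagonal in both pairs of bases. Hence
$$g'=\operatorname{diag}(\beta,\beta^{-1})\,g\,\operatorname{diag}(\alpha^{-1},\alpha)$$
with $\alpha,\beta\in\hZ^\times$. The units $\beta/\alpha$ and $\beta\alpha$ are rational, so each is $\pm1$. Their product is a square, so they are equal. Thus $g'=\pm g$ and $M\cong M'$.

\emph{Flat manifolds.} The six orientable flat manifolds have different first homology groups, so $M'\cong\pm M$. Three of them admit orientation reversing homeomorphisms. The others are the $T_A$ with $A$ of order $3$, $4$ or $6$. Put $n=4$ if the order is $4$, and $n=3$ otherwise.

Suppose that $M'=-M=T_{A^{-1}}$, and write $\lambda\equiv\epsilon=\pm1$ modulo the order of $A$. The form $Q(x)=x\wedge Ax$ is $\pm(x_1^2+x_2^2)$ or $\pm(x_1^2+x_1x_2+x_2^2)$ in a suitable basis. It takes only one invertible value modulo $n$. By \eqref{bundle}, $-\epsilon\,Q(Px)=\det P\cdot Q(x)$. Hence $\lambda\det P\equiv-1\pmod n$, a contradiction.

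\emph{Nil manifolds.} By (P2), $M'\cong\pm M$. Choose corresponding finite covers that are circle bundles over the torus. The closure of the fiber is the center of the completed group. Comparing extension classes as in Lemma \ref{seifert} gives $\eu'=\lambda^2\eu\neq0$, so $\eu'=\eu$. The sign of the Euler number is the same for all such covers of $M$, and it changes with the orientation. Hence $M'\cong M$. \hfill$\square$

\subsection*{Proof of Proposition \ref{irreducible}, remaining cases}
Let $M$ be Seifert fibered over an orientable hyperbolic orbifold. If $\eu\ne0$, then $\lambda^2$ is rational by Lemma \ref{seifert}, so $\lambda^2=1$. If $\eu=0$, then $\lambda^2\equiv1$ modulo every $p_i$ by Proposition \ref{scale}(a). In both cases Lemma \ref{seifert} shows that $M$ and $M'$ have the same base, the same oriented Seifert invariants and the same Euler number. So $M\cong M'$.

If the base is not orientable, the orientation covers are matched. Their Seifert invariants are those of $M$ and $M'$, each taken twice, and their Euler numbers and the Euler characteristics of their bases are doubled. So the same argument applies.

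If $M$ is hyperbolic, then $\Phi$ is induced by a homeomorphism by (P5). This homeomorphism has degree one.

If $M$ is not geometric, then $M\cong M'$ by Lemma \ref{jsj}(c) and Proposition \ref{scale}(b). \hfill$\square$

\subsection*{Proof of Theorem \ref{main}}
We have shown (a)$\Rightarrow$(c).

The implication (c)$\Rightarrow$(b) is Funar's argument \cite{Fu}. Choose $x$ with $x^3=\Delta_+/D$, so that $x^6=\Delta_+/\Delta_-$. The normalized $S$--matrix and $x^{-1}$ times the twist matrix define a representation $R$ of $\SL_2(\Z)$. Its kernel is a congruence subgroup \cite{NS,DLN}. For hyperbolic $A$ one has
$$Z_\C(T_A)=x^{\Psi(A)}\tr R(A),$$
where $\Psi$ is Rademacher's integer valued class function, with a suitable overall sign \cite{Je,Fu}.

For locally conjugate $A,B$ the traces of $R(A)$ and $R(B)$ agree. Also $\Psi(A)\equiv\Psi(B)\pmod{12}$. Indeed, together with the sign of the trace, $\Psi$ modulo $12$ computes the abelianization of $\SL_2(\Z)$, which factors through $\SL_2(\Z/12)$. By multiplicativity, (b) holds with
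$$n=\tfrac16\sum_i\big(\Psi(A_i)-\Psi(B_i)\big).$$

Finally assume (b). The center of $\A$ has $\Delta_+=\Delta_-$, and its invariant $\tau$ equals $(\dim\A)^{1+b_1(M)}\TV_\A(M)$ \cite{TV2}. For $\A=\Vect_{\Z/\ell}$ with $\ell$ a large prime, this is $\ell^{2b_1(M)}$. So $b_1(M)=b_1(M')$, and (a) follows. \hfill$\square$

\subsection*{Proof of Theorem \ref{relative}}
By unitarity and gluing, the closed manifolds $W\cup_\Sigma-W$, $W\cup_\Sigma-W'$ and $W'\cup_\Sigma-W'$ satisfy condition (a) of Theorem \ref{main} in pairs.

The double $W\cup_\Sigma-W$ has no Anosov summand. To see this, cut $W$ along essential spheres and disks. The irreducible summands of the double are then closed summands of $\pm W$, or doubles of irreducible manifolds with non-empty incompressible boundary. If a double of the second kind had solvable fundamental group, its half would be an $I$--bundle over the torus or the Klein bottle, and the double would be flat.

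By Theorem \ref{main}, the three closed manifolds are therefore homeomorphic as oriented manifolds. Calegari, Freedman and Walker \cite{CFW} construct a complexity $c$ of closed oriented 3--manifolds such that
$$c(W\cup_\Sigma-W')\le\max\big(c(W\cup_\Sigma-W),\ c(W'\cup_\Sigma-W')\big),$$
with equality only if $W\cong W'$ relative to $\Sigma$. Equality holds here, and the theorem follows. \hfill$\square$

\end{document}
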